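# Wild 1-1 Integral Currents

Claude

*Autonomous unpublished manuscript*

**Abstract:** *We prove that in a generic almost complex manifold of dimension at least 4, every smooth integral 2-chain can be replaced by an integral current with the same boundary and with complex tangent planes. Consequently every class in $H_2(M,\mathbb Z)$ contains an almost complex integral cycle, and some of these cycles have no regular point: the Harvey–Shiffman theorem fails for generic $J$. We also construct a weakly $J$-holomorphic $W^{1,2}$ map from a smooth almost complex 4-manifold to $\mathbb{CP}^1$ whose singular set has positive measure.*

## 1. Introduction

Let $(M^{2p},J)$ be a smooth almost complex manifold, $p\ge 2$. In the terminology of Rivière and Tian [RT2], a 2-current $C$ is an *almost complex integral cycle*, or *1-1 integral cycle*, if it has the following properties.

i) *Rectifiability:* $C$ is locally rectifiable, with integer multiplicity.

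ii) *Closedness:* $\partial C=0$.

iii) *Complex tangent planes:* almost every approximate tangent plane of $C$ is $J$-invariant.

We call almost complex any integral current satisfying iii), with or without boundary. No condition is put on the orientation. The current is *positive* if almost every tangent plane carries its complex orientation.

The basic question is whether such a cycle is a locally finite integer combination of $J$-holomorphic curves. For integrable $J$ it is. This was proved by King [Ki] for positive cycles, by Harvey and Shiffman [HS] for cycles of arbitrary sign with $\mathcal H^3(\operatorname{spt}C)=0$, and by Alexander [Al] in general.

For non-integrable $J$, positive cycles were treated in [RT2] when $J$ is locally compatible with a symplectic form, which is automatic in dimension 4. De Lellis, Spadaro and Spolaor [DSS] removed that hypothesis; see [Sp] for positive cycles of higher dimension. The main theorem of [RT2] is stated without a sign condition, but its proof, like the later ones, uses that the cycle is calibrated or semicalibrated. To our knowledge the case of arbitrary signs has remained open.

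A second question in [RT2] is the conjecture that the singular set of a weakly $J$-holomorphic $W^{1,2}$ map $u$ has finite $\mathcal H^{2p-4}$-measure. For projective targets and locally approximable maps, the case $p=2$ is proved in [RT1]. Recently Caniato [Ca] showed, for projective targets, that the singular set is countably $(2p-4)$-rectifiable if $d(u^*\omega_{FS})=0$. He proved that this closedness is automatic for real analytic $J$, and asked whether it is automatic for smooth $J$.

We answer these questions in the negative. For cycles, the reason is the absence of conservation laws. Call a real 2-form *anti-invariant* if $\alpha(J\cdot,J\cdot)=-\alpha$. Condition iii) means that $C$ annihilates such forms, so a closed anti-invariant form restricts the possible boundaries and homology classes of $C$. In $\mathbb C^p$ this is the moment condition of Harvey and Lawson [HL].

Let $\mathcal D\alpha$ be the part of $d\alpha$ of type $(2,1)+(1,2)$; in dimension 4, $\mathcal D=d$. We say that $J$ is *non-conservative* if near each point there are a real smooth function $\Delta$ and a linear differential operator $P$ with smooth coefficients such that

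i) $\Delta$ has no zero of infinite order;

ii) $P(\mathcal D\alpha)=\Delta\,\alpha$ for every anti-invariant form $\alpha$.

This property is generic (Lemma A.1). On a compact manifold it holds on an open dense set of structures, and hence for many real analytic ones. Our main result is the following.

**Theorem 1.** *Let $J$ be non-conservative, and let $T$ be a smooth singular 2-chain with integer coefficients in an open set $U\subset M$. There is an almost complex integral current $C$, compactly supported in $U$, such that $\partial C=\partial T$, $C-T$ is a boundary in $U$, and $\mathcal H^2(\operatorname{spt}C)<\infty$.*

**Corollary 1.** *Let $J$ be non-conservative.*

*a) Every class in $H_2(M,\mathbb Z)$ is represented by an almost complex integral cycle.*

*b) Every nonempty open set contains nonzero compactly supported almost complex integral cycles of arbitrarily small mass, with support of finite $\mathcal H^2$-measure.*

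*c) If $M$ is compact, the cycle in a) can be chosen with support equal to $M$. It then has no regular point.*

Small balls contain no compact $J$-holomorphic curve. So by b) the Harvey–Shiffman theorem fails for generic $J$, even under its original support hypothesis. Taking $p=2$, positivity must be added to the statement of [RT2, Theorem 1]. Part a) is an integral Hodge statement for curves in which no obstruction remains. We do not treat every non-integrable $J$, nor cycles of higher dimension.

For maps we prove that there is no partial regularity at all.

**Theorem 2.** *Let $\mathcal F$ be a compact nowhere dense subset of the open unit ball of $\mathbb C^2$. There exist a smooth almost complex structure $J$, standard outside this ball and arbitrarily $C^\infty$-close to the standard structure, and a weakly $J$-holomorphic map $u\in W^{1,2}_{loc}(\mathbb C^2,\mathbb{CP}^1)$, such that*
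$$\mathcal F\subset\operatorname{spt}d(u^*\omega_{FS})\subset\operatorname{Sing}u .$$

The set $\mathcal F$ may have almost full measure in the ball, and products with $\mathbb C^{p-2}$ give examples in every dimension. This disproves the conjecture in the form stated in [RT2] and answers Caniato's question. It does not affect the version which assumes $d(u^*\omega_{FS})=0$.

Theorem 1 is proved by iteration. The errors are small, nearly holomorphic discs, which we call tiles. By adding simple poles to a tile, we concentrate its error in a few tiny ellipses. Up to smaller errors, such an ellipse is determined by a point charge with values in $\Lambda^2\mathbb C^p$.

A meromorphic deformation of a $J$-holomorphic disc which almost vanishes on the boundary gives a linear relation between charges. The non-conservative property says that each charge is approximately an integral of such relations. The main difficulty is that each disc costs area, however small the deformation. We therefore reduce the integral to a sum with very few terms, using a reduction to a lattice and Carathéodory's theorem. The areas then form a convergent series.

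Several ideas have antecedents. The operator $P$ comes from Gromov's algebraic solvability of generic underdetermined systems [Gr, §2.3.8]. The limiting currents resemble Wolff's series of simple poles which vanish outside a disc [Wo], and the repeated insertion of dipoles recalls [Ri]. In Theorem 2 we hide each cut-off under a much larger solution, as in Pliś's counterexamples to unique continuation [Pl].

Chapter 2 introduces tiles and states the inductive step, Proposition 1. Chapter 3 converts tiles into charges, and chapter 4 solves the linear problem. Chapter 5 proves Theorem 1 and its corollary. Chapter 6, which is independent of the others, proves Theorem 2. Genericity is established in the appendix.

## 2. Preliminaries

**Notations:** $\mathbb D$ is the closed unit disc, $[\![\Omega]\!]$ is integration over $\Omega$, and $[x]$ is the Dirac mass at $x$. A loop is identified with its 1-current. For a map $f$ on $\mathbb D$ we write $\partial f=\partial f_*[\![\mathbb D]\!]$. A *$J$-chain* is a finite signed sum of $J$-holomorphic images of compact smooth planar domains. Its area is the sum of their areas. For currents we refer to [Fe].

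**Preliminaries:** Through chapter 5 we work in a small coordinate ball $B$, with estimates uniform near its closure. Let $m\ge1$ bound the order of $P$ and the order of the zeros of $\Delta$. Choose a smooth family of complex linear isomorphisms $\Phi(x):\mathbb C^p\to(T_xM,J_x)$. For a map $F$ of the variable $z=s+it$, write
$$\Phi(F)^{-1}dF=\partial_JF\,dz+\bar\partial_JF\,d\bar z .$$
Taylor's formula gives, for small $\mathbb C^p$-valued $V$,
$$\bar\partial_J\big(F+\Phi(F)V\big)=\bar\partial_JF+D_FV+R,\qquad D_FV=\bar\partial V+A_FV. \tag{2.1}$$
Here $A_F$ is a real linear endomorphism, linear in $dF$, with coefficients smooth in $F$. The remainder is $R=R_1(V,V,dF)+R_2(V,dV)$, where $R_1,R_2$ are multilinear with coefficients smooth in $(F,V)$.

Anti-invariant forms $\alpha$ correspond bijectively to functions $a$ with values in $(\Lambda^2\mathbb C^p)^*$, through
$$F^*\alpha=\operatorname{Re}\langle a(F),\partial_JF\wedge\bar\partial_JF\rangle\,ds\wedge dt. \tag{2.2}$$

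We use three classical facts [Ve], [NW], [Si].

- **(F1)** The Cauchy transform $\bar\partial^{-1}=\frac1{\pi z}*$ is bounded from $L^4(\mathbb D)$ to $W^{1,4}(\mathbb D)\subset C^0$, and from $C^{1/2}(\mathbb D)$ to $C^{1,1/2}(\mathbb D)$.
- **(F2)** A $J$-holomorphic map $u$ of class $W^{1,4}$ is smooth. If its oscillation $\omega$ on a disc of radius $\rho$ is small, then $\rho^j|\nabla^ju|\le K_j\omega$ at the centre, for $j\ge1$.
- **(F3)** Every complex line in $T_xM$ is tangent to a smooth local foliation by $J$-holomorphic discs.

Shrinking $B$, we fix $p^2$ such foliations whose tangent bivectors $T_b$ span the real $(1,1)$-bivectors at each point.

Set
$$\Lambda=6m+4p+4,\qquad \kappa=\frac1{100\Lambda}.$$
Let $\varepsilon>0$ be small; it is fixed in chapter 5. Let $k\ge10/\varepsilon$ be an integer. The main parameter is $E\to0$, and
$$r=E^\kappa .$$
Constants $K$ may depend on $\varepsilon$ and $k$, but not on $E$. We write $X\lesssim Y$ if $X\le E^{-c\varepsilon}Y$ for all small $E$, with $c$ **independent of $\varepsilon$ and $k$**. In particular $K\lesssim1$ and $\log(1/E)\lesssim1$.

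A *tile of size $(\ell,\delta)$*, where $0<\delta\le\ell$, is a smooth map $f$ on $\mathbb D$ with
$$|\nabla^jf|\le\ell\quad(1\le j\le k),\qquad|\bar\partial_Jf|\le\delta .$$
It need not be an immersion. Its *scale* is $\ell$ and its *weight* is $\ell\delta$. An *$E$-tile* has scale at most $r$ and weight at most $E$.

**Lemma 1 (cutting into tiles).** *Let $\Omega\subset\mathbb D$ be a compact domain bounded by round circles whose radii and mutual distances are at least $20\rho$. Let $0<\delta\le\ell$, with $\ell$ small. Let $F$ on $\Omega$ and $\gamma$ on $\partial\Omega$ be smooth maps with*
$$|\nabla^jF|,\ |\nabla^j\gamma|\le\ell\rho^{1-j}\quad(1\le j\le k),\qquad|\bar\partial_JF|\le\delta,\qquad|\gamma-F|\le\delta .$$
*Put $\ell'=\ell\rho+\delta$. Then $\gamma_*[\![\partial\Omega]\!]=\partial C+\sum\pm\partial f_i$, where $C$ is a $J$-chain of area at most $K\ell^2$, and the $f_i$ are at most $K\mathcal H^1(\partial\Omega)/\rho$ tiles of size $\big(K\ell',K\delta(\ell'/\delta)^{1/k}\big)$. All of them lie within $K\delta$ of $F(\Omega)$.*

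**Proof of lemma 1.** Look for a $J$-holomorphic map $\tilde F=F+\Phi(F)V$ with $V=\bar\partial^{-1}g$, where $g\in L^4(\Omega)$ is extended by zero. By (2.1) the equation is $g=-\bar\partial_JF-A_FV-R$. By (F1) the right side is a contraction of the ball of radius $K\delta$, uniformly in $\Omega$.

Hence $|\tilde F-F|\le K\delta$, and $\tilde F$ has area at most $K\ell^2$. By (F2), $\rho^j|\nabla^j\tilde F|\le K\ell'$ at distance at least $\rho$ from $\partial\Omega$.

Extend $\gamma-F$ radially from each boundary circle, and add it to $F$. Use a cut-off to interpolate between this map, within distance $\rho$ of $\partial\Omega$, and $\tilde F$, beyond distance $2\rho$. The resulting map $G$ equals $\gamma$ on $\partial\Omega$ and satisfies
$$|G-F|\le K\delta,\qquad\rho^j|\nabla^j(G-F)|\le K\ell'\quad(1\le j\le k).$$
The interpolation inequality between $C^0$ and $C^k$ gives $\rho|\bar\partial_JG|\le K\delta(\ell'/\delta)^{1/k}$.

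Along each boundary circle take a collar of width between $3\rho$ and $9\rho$ which, in a dilated logarithmic coordinate, is $(\mathbb R/n\mathbb Z)\times[0,1]$. Off the collars $G=\tilde F$, and this defines $C$.

Let $\Sigma(a,b)$ be the rectangle $[a,b]\times[0,1]$ with fixed convex caps attached to its ends, so that it is a smooth domain. As a current, the collar equals
$$\sum_{i=1}^n\big(\Sigma(i,i+2)-\Sigma(i,i+1)\big).$$
Up to translation only two domains occur, and their Riemann maps are smooth up to the boundary. Composing $G$ with these maps gives the tiles. ∎

For a 1-cycle $\Gamma$ we write $\Gamma\equiv0$ if
$$\Gamma=\partial C+\sum\pm\partial f_i,$$
where $C$ is a $J$-chain of area $\lesssim r^2$, and the $f_i$ are $\lesssim1$ tiles of scale $\lesssim r$ and weight $\lesssim Er$. We also require everything to lie within distance $\lesssim r$ of a reference point, which will be the point $f(0)$ of Proposition 1. We may add $\lesssim1$ congruences of this kind.

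Call $(F,\gamma)$ a *piece of size $(\ell,\delta)$* if, after a dilation of $\Omega$, the bounds of Lemma 1 hold up to $\lesssim$, with $\rho\gtrsim1$. Unless otherwise stated, $\gamma=F$. For such a piece,
$$\delta\lesssim\ell\lesssim r,\quad\ell\delta\lesssim Er\quad\Longrightarrow\quad\gamma_*[\![\partial\Omega]\!]\equiv0. \tag{2.3}$$
Indeed, we may increase $\delta$ and $\ell$ so that $E\le\delta\le\ell$, and then $(\ell/\delta)^{1/k}\lesssim1$.

The goal of the next chapters is the following statement.

**Proposition 1.** *If $f$ is an $E$-tile, then $\partial f\equiv0$.*

## 3. From tiles to point charges

For $\tau,\nu\in\mathbb C^p$, let $Q(x,\tau,\nu)$ be the ellipse
$$\phi\mapsto x+\Phi(x)\big(e^{i\phi}\tau+e^{-i\phi}\nu\big).$$
Its *charge* is the $\Lambda^2\mathbb C^p$-valued measure $(\tau\wedge\nu)[x]$. Note that $Q(x,\nu,\tau)=-Q(x,\tau,\nu)$.

In this chapter $W$ is either $E$ or $E^{99/100}$, so that $W^{21/20}\le Er$. Put $S=W^{2/5}$. An ellipse is *$W$-admissible* if $|\tau|,|\nu|\lesssim S$ and $|\tau||\nu|\lesssim W$.

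**Lemma 2 (only the charge matters).**

*a) An admissible ellipse with $|\tau||\nu|\lesssim Er$ is $\equiv0$.*

*b) A sum of $\lesssim1$ admissible ellipses with zero total charge is $\equiv0$.*

**Proof of lemma 2.** We treat one centre $x$ at a time, use the chart $y\mapsto x+\Phi(x)y$, and write $Q(\tau,\nu)$. If $|H|\lesssim S$, then $|\bar\partial_JH-\bar\partial H|\lesssim S|dH|$. So a holomorphic map with $|H|\lesssim S$ near a domain of bounded shape is a piece of size $(S,S^2)$, and (2.3) applies.

For a), we may suppose $|\nu|\le|\tau|$. The ellipse bounds the tile $z\tau+\bar z\nu$, of weight $\lesssim|\tau||\nu|+S^3\lesssim Er$.

For b), we first show that
$$Q(\lambda\tau,\nu/\lambda)\equiv Q(\tau,\nu)\qquad(\lambda\in\mathbb C^*) \tag{3.1}$$
when both ellipses are admissible. By a) we may assume $|\tau||\nu|\ge Er$, so that $|\log|\lambda||\lesssim1$. The difference then bounds the image under $z\tau+\nu/z$ of a signed sum of $\lesssim1$ annuli of ratio between 2 and 4. This proves (3.1).

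Next we show that, for $|\tau|,|\nu|,|\nu'|\lesssim\sqrt W$,
$$Q(\tau,\nu+\nu')\equiv Q(\tau,\nu)+Q(\tau,\nu'). \tag{3.2}$$
Put $a=W^{-1/20}$, and consider
$$H(z)=z\tau+\frac\nu z+\frac{\nu'}{z-a}\qquad\text{on }\{|z|\le a^2,\ |z|\ge1,\ |z-a|\ge1\}.$$
Here $|H|\lesssim S$. Cut the domain into one pair of pants of bounded shape and $\lesssim1$ annuli of ratio between 2 and 4.

On the outer circle, replace $H$ by $z\tau+(\nu+\nu')/z$. The adjacent piece then has size $(S,\sqrt W a^{-3})$. On each inner circle, delete the term with the other pole. The adjacent piece then has size $(\sqrt W,\sqrt W/a)$. All these weights are $W/a=W^{21/20}$. By (2.3) and (3.1),
$$Q(\tau,\nu+\nu')\equiv Q(\tau,\nu)+Q',$$
where $Q'$ is the translate of $Q(\tau,\nu')$ by $a\tau$. The case $\nu=0$ gives $Q'\equiv Q(\tau,\nu')$, and (3.2) follows.

By (3.1) we may take $|\tau|,|\nu|\lesssim\sqrt W$ in all the given ellipses. Expand both vectors in the standard basis, using (3.2) and antisymmetry. By (3.1) the diagonal terms reduce to $Q(\lambda e_i,\lambda e_i)=0$. We obtain
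$$Q(\tau,\nu)\equiv\sum_{i<j}Q\big(\sqrt W e_i,\ W^{-1/2}(\tau\wedge\nu)^{ij}e_j\big).$$
By (3.2), the right side is additive in $\tau\wedge\nu$. ∎

**Lemma 3 (poles produce ellipses).** *Let $\ell\delta=W$, $\delta\le\ell\le r$ and $\sigma=\delta/S$. Let $z_i\in\mathbb D$ be points at distance at least $100\rho$ from each other and from $\partial\mathbb D$, where $\rho\gtrsim1$. Put $d(z)=\min(\rho,\min_i|z-z_i|)$. Let $F$ be smooth on $\{d\ge\sigma\}$, and let $\gamma$ be a smooth loop. Assume, for $1\le j\le k$, that*

*i) $d^j|\nabla^jF|\lesssim\ell d+\delta/d$ and $d\,|\bar\partial_JF|\lesssim E+\delta^2/d^2$;*

*ii) $|\nabla^j\gamma|\lesssim\ell$ and $|\gamma-F|\lesssim E$ on $\partial\mathbb D$;*

*iii) there are $x_i,\tau_i,\nu_i$ with $|\tau_i|\lesssim\ell$ and $|\nu_i|\lesssim\delta$ such that, on $|z-z_i|=\sigma$,*
$$\Big|F(z)-x_i-\Phi(x_i)\Big(\tau_i(z-z_i)+\frac{\nu_i}{z-z_i}\Big)\Big|\lesssim W^{7/10}.$$

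*Then $\gamma\equiv\sum_iQ(x_i,\sigma\tau_i,\nu_i/\sigma)$, and these ellipses are $W$-admissible.*

**Proof of lemma 3.** We have $\sigma\le W^{1/10}$ and $\ell\sigma=W^{3/5}$, which gives admissibility. Cut the domain along the circles $|z-z_i|=\rho$, and cut the remaining annuli into $\lesssim1$ annuli of ratio between 2 and 4.

The outer piece, with outer boundary loop $\gamma$, has size $(\ell,E+\delta^2)$. An annulus of radius $d$ has size $(\ell d+\delta/d,\ E+\delta^2/d^2)$. Since $\delta/d\le S$, its weight is $\lesssim Er+WS+S^3$. The innermost annulus, with the ellipse as inner boundary loop, has size $(S,W^{7/10})$. In every case (2.3) applies. ∎

**Lemma 4 (a tile is a sum of ellipses).** *The boundary of an $E$-tile $f$ is congruent to a sum of $\lesssim1$ ellipses which are $E$-admissible.*

**Proof of lemma 4.** Increasing the size of $f$, we may assume $\ell\delta=E$ and $\delta\le\ell\le r$. Let $g=\bar\partial_Jf$ and $N=\lceil E^{-\varepsilon}\rceil$. Jackson's theorem gives a polynomial $g_N(z,\bar z)$ of degree at most $N$ with
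$$|g-g_N|\le KN^{1-k}\le E^2\quad\text{on }\mathbb D.$$
On $\mathbb D$, the Cauchy transform of $1_{\mathbb D}g_N$ is a polynomial $V_0(z,\bar z)$ of degree at most $N+1$, and $|V_0|\le K\delta$. On the unit circle it equals
$$V_0(z,1/z)=\sum_{j=1}^{N+1}c_jz^{-j},\qquad|c_j|\le K\delta.$$
Put $b=1-1/N$ and
$$H(z)=V_0(z,1/z)\,\frac{z^{N^2}}{z^{N^2}-b^{N^2}}=\sum_{i=1}^{N^2}\frac{\nu_i}{z-z_i}.$$
The poles $z_i$ are equally spaced on $|z|=b$, and $|\nu_i|\le K\delta$. On the unit circle, $|H-V_0|\le K\delta e^{-N}$.

Let $V=H-V_0$ and $F=f+\Phi(f)V$. We apply Lemma 3 with $W=E$, $\rho=N^{-2}/100$ and $\gamma=f|_{\partial\mathbb D}$. Condition ii) is clear.

Markov's inequality for $V_0$ and the partial fraction expansion of $H$ give $d^j|\nabla^jV|\lesssim\delta/d$ for $0\le j\le k$. By (2.1), $\bar\partial_JF=g-g_N+A_fV+R$. These two facts give i).

For iii), write $V=\nu_i/(z-z_i)+V_i$ near $z_i$, and set
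$$F_i=f+\Phi(f)V_i,\qquad x_i=F_i(z_i),\qquad\tau_i=\partial_JF_i(z_i).$$
Then $|\nabla F_i|+|\nabla^2F_i|\lesssim\ell$ and $|\bar\partial_JF_i|\lesssim E$. By Taylor's formula, the error in iii) is
$$\lesssim\ell\sigma^2+E\sigma+(\ell\sigma+\delta)\,\delta/\sigma\lesssim E^{7/10}.\qquad∎$$

## 4. The linear problem: removing a charge

Put $h=r^\varepsilon$. Choose an integer $n$ with $n\varepsilon\ge3\Lambda$, and put $\eta=h^{1/(3n)}$.

An *$r$-disc* is a $J$-holomorphic map $u$ on $3\mathbb D$ with $|du|\le K_0r$, where $K_0$ is a fixed large constant. By (F2), all its derivatives are $O(r)$ on $2\mathbb D$. We multiply $A_u$ by a fixed cut-off, equal to 1 on $\mathbb D$ and supported in $2\mathbb D$, and regard $D_u$ as an operator on $\mathbb C$.

The Neumann series
$$G_u=\sum_{j\ge0}(-\bar\partial^{-1}A_u)^j\,\bar\partial^{-1}$$
converges. It satisfies $D_uG_u=\mathrm{id}$, and $G_uD_u\xi=\xi$ for compactly supported $\xi$. Its kernel satisfies, for $z,\zeta\in\mathbb D$,
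$$\Big|G_u(z,\zeta)-\frac1{\pi(z-\zeta)}\Big|\le Kr\log\frac4{|z-\zeta|},\qquad|\nabla^jG_u(z,\zeta)|\le\frac{K_j}{|z-\zeta|^{1+j}}. \tag{4.1}$$
The first bound follows from the series. The second follows by interior elliptic estimates: off the diagonal, the kernel solves $D_uG_u=0$ in $z$ and the transposed system in $\zeta$.

For a $\mathbb C^p$-valued measure $\mathsf m$ on $\mathbb D$, put $u_\sharp\mathsf m=u_*(\partial_Ju\wedge\mathsf m)$. A *relation* is a measure $u_\sharp\mathsf m$, where $u$ is an $r$-disc and $\mathsf m$ satisfies the following conditions:

- it has at most $K\eta^{-2}$ atoms, lying in $\frac12\mathbb D$ at mutual distances at least $h$, and no other mass;
- its total variation satisfies $\|\mathsf m\|\le1$;
- $|G_u\mathsf m|\le r^{2\Lambda}$ on $\partial\mathbb D$.

The set of relations is stable under multiplication by numbers in $[-1,1]$.

Relations are produced by discretization. For smooth $g$ supported in $\frac12\mathbb D$, and $y\in[0,1]^2\subset\mathbb C$, put
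$$g^y=\eta^2\sum_{\zeta\in\eta(\mathbb Z[i]+y)}g(\zeta)[\zeta].$$
The average of $g^y$ over $y$ is $g\,ds\,dt$. Poisson summation and (4.1) give, for every $j\ge3$,
$$|G_u(g^y-g)|\le K_j\eta^j\|g\|_{C^j}\quad\text{on }\partial\mathbb D. \tag{4.2}$$
Suppose $\xi$ is supported in $\frac12\mathbb D$ and $D_u\xi=\mathsf m_0+g$, with $\|g\|_{C^j}\le K_j$ for all $j$. Since $G_uD_u\xi$ vanishes on $\partial\mathbb D$, (4.2) shows that $G_u(\mathsf m_0+g^y)$ is smaller there than any power of $r$.

**Lemma 5 (moving a charge).** *Let $|x-x'|\le h^2r$, and let $q\in\Lambda^2\mathbb C^p$ with $|q|\le1$. Then*
$$q[x]-q[x']=\sum t_aR_a+e.$$
*Here the $R_a$ are at most $K$ relations, $\sum|t_a|\le K/r$, and $e$ consists of at most $K\eta^{-2}$ atoms with $\|e\|\le Kh$. All the discs and atoms lie within $Kr$ of $x$. The decomposition is $\mathbb R$-linear in $q$ and Borel in $(x,x')$.*

**Proof of lemma 5.** It suffices to treat a real basis of elements $q=\tau\wedge\nu$ with $|\tau|=|\nu|=1$. Let $x''=x+hr\Phi(x)\tau$. There are $r$-discs $u,u'$, depending continuously on $(x,x')$, with
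$$u(0)=x,\qquad u'(0)=x',\qquad u(h)=u'(h)=x'',$$
such that $\partial_Ju$ and $\partial_Ju'$ equal $r\tau+O(hr)$.

To construct them, start from the affine complex discs through these points, for which $\|\bar\partial_J\|_{C^{1/2}}\le Kr^2$. Apply the contraction of Lemma 1 in $C^{1/2}(3\mathbb D)$, after subtracting from $\bar\partial^{-1}g$ the affine holomorphic function which agrees with it at $0$ and $h$. This modified operator is bounded into $C^{1,1/2}$ uniformly in $h$.

Let $\mathsf m_0=\nu([0]-[h])$. Let $\chi$ be a real cut-off, equal to 1 on $\frac14\mathbb D$ and supported in $\frac12\mathbb D$. Then
$$D_u(\chi G_u\mathsf m_0)=\mathsf m_0+g,\qquad g=(\bar\partial\chi)G_u\mathsf m_0,$$
and $\|g\|_{C^j}\le K_jh$ by (4.1). So $\frac13u_\sharp(\mathsf m_0+g^0)$ is a relation. Moreover $r^{-1}u_\sharp(\mathsf m_0+g^0)$ equals $q[x]-q[x'']$ plus atoms of total mass $O(h)$. Do the same with $u'$ and subtract. ∎

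The next lemma is the only place where the hypothesis on $J$ is used.

**Lemma 6 (a diffuse charge is an average of relations).** *For each $x$ there is a probability measure $\lambda_x$, supported within $h^2r$ of $x$, with the following property. For $|q|\le1$, the measure $r^{\Lambda-3}q\lambda_x$ is an average of relations whose discs lie within $Kr$ of $x$.*

**Proof of lemma 6.** Put $\rho=h^2r\ge r^2$. Let $\beta\ge0$ be a standard bump function on the ball of radius $\rho$ about $x$. The zeros of $\Delta$ have order at most $m$, so Taylor's formula gives
$$Z=\int\Delta^2\beta\ge K^{-1}\rho^{2p+2m}.$$
Set $\lambda_x=Z^{-1}\Delta^2\beta\,dx$.

The contractions of a 3-form with the bivectors $T_b$ determine its part of type $(2,1)+(1,2)$. Hence
$$\Delta\alpha=\sum_bP_b(\iota_{T_b}d\alpha),$$
with differential operators $P_b$ of order at most $m$. Pair this identity with $Z^{-1}\Delta\beta q$, integrate by parts, and apply Fubini's theorem along the leaves $u_{b,w}$ of the $b$-th foliation. With $a$ as in (2.2), we get
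$$\int\operatorname{Re}\langle a,q\rangle\,d\lambda_x=\sum_b\int dw\int u_{b,w}^*(\iota_{X_b}d\alpha).$$
The vector fields $X_b$ do not depend on $\alpha$. They are supported in $\operatorname{spt}\beta$, and $\rho^j|\nabla^jX_b|\le K_j\rho^{-3m-2p}$.

Parametrize a portion of radius $K\rho$ of each leaf as an $r$-disc $u$, in such a way that $V=\Phi(u)^{-1}X_b(u)$ is supported in $\frac12\mathbb D$. Then $\|V\|_{C^j}\le K_jr^{4-\Lambda}$.

Differentiate $\int(u+\lambda\Phi(u)V)^*\alpha$ at $\lambda=0$. Cartan's formula, (2.1) and (2.2) give
$$\int u^*(\iota_{X_b}d\alpha)=\int\operatorname{Re}\langle a(u),\partial_Ju\wedge D_uV\rangle\,ds\,dt .$$
Since $a$ is arbitrary, we have the identity of measures
$$q\lambda_x=\sum_b\int u_\sharp(D_uV\,ds\,dt)\,dw .$$
Finally, write $D_uV\,ds\,dt$ as the average of $(D_uV)^y$, and use (4.2). ∎

**Lemma 7 (few relations suffice).** *For each $x_1$ and $|q|\le1$ we have*
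$$q[x_1]=\sum t_aR_a+e .$$
*Here the $R_a$ are $\lesssim1$ relations, $\sum|t_a|\le r^{-\Lambda}$, and $e$ consists of $\lesssim1$ atoms with $\|e\|\le r$. Everything lies within $r/h$ of $x_1$.*

**Proof of lemma 7.** Take a cubic lattice with spacing comparable to $h^2r$, such that every point is within $h^2r$ of it. Use Lemma 5 to move $q[x]$ to a nearest lattice point, chosen in a Borel way. Apply the same procedure to each atom of the error, and repeat $n$ times in all. This gives
$$q[x]=\Pi(q[x])+\sum t_aR_a+e, \tag{4.3}$$
where $\Pi(q[x])$ is supported on the lattice, and
$$\|\Pi(q[x])\|\le2,\qquad\sum|t_a|\le K/r,\qquad\|e\|\le(Kh)^n\le r^{2\Lambda}.$$
The number of relations and atoms is at most $(K\eta^{-2})^n\le h^{-1}$, and all lie within $Kr$ of $x$. The map $\Pi$ is linear in $q$ and Borel in $x$, so it extends to all finite measures by integration.

Let $\mathcal W$ be the space of $\Lambda^2\mathbb C^p$-valued measures on the lattice points within $r/h$ of $x_1$, with the total variation norm. Then $\dim\mathcal W\le Kh^{-6p}\lesssim1$. Let $\mathcal R$ be the set of relations whose discs lie within $r/2h$ of $x_1$. We claim that
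$$\operatorname{dist}\big(\Pi(q[x_1]),\ r^{2-\Lambda}\operatorname{conv}(\Pi\mathcal R)\big)<r^2 . \tag{4.4}$$

If not, there is a linear form $L$ on $\mathcal W$, of norm 1, such that
$$L\Pi(q[x_1])\ge r^2+r^{2-\Lambda}s_0,\qquad s_0=\sup_{R\in\mathcal R}|L\Pi R| .$$
Put $\varphi(x)=\sup_{|q'|\le1}|L\Pi(q'[x])|\le2$. Apply $L\Pi$ to the identity
$$q'[x]=q'\lambda_x+\int\big(q'[x]-q'[x']\big)\,d\lambda_x(x').$$
For $|x-x_1|\le r/4h$, Lemmas 5 and 6 give
$$\varphi(x)\le2r^{3-\Lambda}s_0+Kh\sup_{|x'-x|\le Kr}\varphi(x').$$
Iterating $n$ times from $x_1$, we get
$$\varphi(x_1)\le4r^{3-\Lambda}s_0+2r^{2\Lambda}<r^{2-\Lambda}s_0+r^2.$$
This contradiction proves (4.4).

By Carathéodory's theorem,
$$\Pi(q[x_1])=\sum t_a\Pi R_a+e_0,$$
with at most $\dim\mathcal W+1$ relations, $\sum|t_a|\le r^{2-\Lambda}$, and $e_0\in\mathcal W$ of norm at most $r^2$. Now remove $\Pi$ by applying (4.3) to $q[x_1]$ and to each atom of each $R_a$. There remain $\lesssim1$ terms. The coefficients sum to at most $Kr^{1-\Lambda}$, and the total error is at most $r^2+Kr^{2+\Lambda}$. ∎

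## 5. The iteration

**Proof of Proposition 1.** By Lemma 4, it suffices to show that an $E$-admissible ellipse $Q$ is $\equiv0$. Write its charge as $E_1q[x_1]$, with $|q|\le1$ and $E_1\lesssim E$, and apply Lemma 7. For each resulting relation $R_a=u_\sharp\mathsf m$, put
$$V=\pi E_1t_a\,G_u\mathsf m,\qquad F=u+\Phi(u)V .$$
We apply Lemma 3 with
$$W=E^{99/100}=Er^{-\Lambda},\qquad\ell=r,\qquad\delta=W/r,\qquad\rho=h/100,\qquad\gamma=u|_{\partial\mathbb D}.$$
The $z_i$ are the atoms of $\mathsf m$, and
$$x_i=u(z_i),\qquad\tau_i=\partial_Ju(z_i),\qquad\nu_i=E_1t_a\,\mathsf m(\{z_i\}).$$

By (4.1), $d^j|\nabla^jV|\lesssim\delta/d$. Since $D_uV=0$ away from the poles, (2.1) gives i). On $\partial\mathbb D$ we have $|V|\lesssim Er^\Lambda$, which gives ii). By (4.1) again, the error in iii) is $\lesssim\ell\sigma^2+\ell\delta+\delta\lesssim W^{7/10}$.

The loop $\gamma$ bounds the $J$-chain $u_*[\![\mathbb D]\!]$, so $\gamma\equiv0$. Hence $E_1t_aR_a$ is the total charge of a sum of $\lesssim1$ admissible ellipses which is $\equiv0$. The same holds for $E_1e$, by Lemma 2 a), because $\|E_1e\|\lesssim Er$.

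Subtracting all these sums from $Q$ leaves zero total charge. Lemma 2 b) gives $Q\equiv0$. ∎

**Lemma 8 (filling a tile).** *For small $E$, the boundary of an $E$-tile $f$ bounds an almost complex integral current of mass at most $r^{3/2}$. Its support has finite $\mathcal H^2$-measure and lies within $r^{1/2}$ of $f(0)$.*

**Proof of lemma 8.** Put $E'=E^{1+\kappa/2}$ and $r'=(E')^\kappa=rE^{\kappa^2/2}$. Consider a tile of size $(\ell,\delta)$ produced by Proposition 1. If $\ell\le r'$, it is an $E'$-tile.

Otherwise we may assume $E\le\delta\lesssim Er/r'$, and we apply Lemma 1 with $\Omega=\mathbb D$ and $\rho=r'/(K\ell)$, for a large $K$. This replaces the tile by a $J$-chain of area $\lesssim r^2$ and by $\lesssim r/r'$ tiles of scale at most $r'$ and weight $\lesssim Er$. For small $\varepsilon$ these are $E'$-tiles.

We now fix $\varepsilon$ so small that all the preceding estimates hold and the final inequalities $\lesssim$ hold with the factor $E^{-\vartheta}$, where $\vartheta=\kappa^2/8$. Thus, up to the boundary of a $J$-chain of area at most $r^2E^{-\vartheta}$, the cycle $\partial f$ is a signed sum of boundaries of at most $E^{-\vartheta}r/r'$ tiles, each an $E'$-tile. Everything lies within $rE^{-\vartheta}$ of $f(0)$.

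Iterate, with $E_0=E$, $E_{j+1}=E_j^{1+\kappa/2}$ and $r_j=E_j^\kappa$. The number $n_j$ of tiles at stage $j$ satisfies
$$n_{j+1}r_{j+1}^2\le n_jr_j^2\,E_j^{3\vartheta}.$$
Hence $n_jr_j^2\le r^2E_{j-1}^{3\vartheta}$ for $j\ge1$. The $J$-chain $C_j$ added at stage $j$ has area at most $n_jr_j^2E_j^{-\vartheta}$. These areas have sum at most $2r^2E^{-\vartheta}\le r^{3/2}$.

So $C=\sum C_j$ converges in mass. It is rectifiable, with integer multiplicity and $J$-invariant tangent planes. The tiles of stage $j$ have total area at most $Kn_jr_j^2\to0$, and therefore $\partial C=\partial f$.

For each $j$, all the $C_i$ with $i\ge j$ lie in $n_j$ closed balls of radius $2r_jE_j^{-\vartheta}$, and $n_jr_j^2E_j^{-2\vartheta}\to0$. Thus, outside an $\mathcal H^2$-null set, $\operatorname{spt}C$ lies in the union of the holomorphic pieces. These have finite total area. The case $j=0$ gives the bound on the location of the support. ∎

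**Proof of Theorem 1.** Cover $T$ by finitely many balls $B$ as above, and subdivide its simplices with mesh $a\to0$. Fix a smooth map of degree one from $\mathbb D$ onto the standard triangle. Composed with this map, each small simplex becomes a tile of size $(Ka,Ka)$, hence an $E$-tile with $E=K^2a^2$.

Replace each tile by the current of Lemma 8. The difference is a cycle in a small ball contained in $U$, so it bounds there. The sum of the replacements is the required current. ∎

**Proof of Corollary 1.** Part a) follows from Theorem 1.

For b), take two distinct small leaves $u,u'$ of one of the foliations, with derivatives up to order $k$ bounded by a small $\ell$, and with $|u-u'|\le E^2$. Apply Lemma 1 with $F=u$, $\gamma=u'|_{\partial\mathbb D}$, $\delta=E^2$ and $\rho=r$. In its proof $\tilde F=u$. So
$$\partial u'=\partial u_*[\![\mathbb D']\!]+\sum\pm\partial f_i,$$
where $\mathbb D'$ is a slightly smaller disc. The $f_i$ are at most $K/r$ tiles, each an $E$-tile close to $u(\partial\mathbb D)$.

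Fill them by currents $C_i$ from Lemma 8. The cycle
$$u'_*[\![\mathbb D]\!]-u_*[\![\mathbb D']\!]-\sum\pm C_i$$
has mass at most $K(\ell^2+r^{1/2})$. Near $u(0)$ it is the difference of two disjoint discs, so it is nonzero.

For c), start from a representative of the class, and let $B_j$ be a countable base of small balls. At step $j$, add if necessary a cycle from b) in $B_j$, so that the sum is nonzero on some test form supported in $B_j$. Choose the masses summable, and small enough to preserve all the earlier non-vanishing conditions. The limit has support $M$. The cones over the added cycles have summable mass, so the homology class is unchanged. ∎

## 6. A weakly holomorphic map with a large singular set

We prove Theorem 2. Use coordinates $(z,w)$ on $\mathbb C^2$, and put
$$N_n=\lceil(3/2)^n\rceil,\qquad\rho_n=e^{-n^3},\qquad n\ge n_0,$$
with $n_0$ large. Any fixed power of $N_n$ or of $1/\rho_{n+1}$ is $e^{o(N_n)}$.

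### 6.1 Constructing the map

An *edge of generation $n$* is a circle $\gamma=\{|z-a|=R,\ w=b\}$, with $\rho_{n-1}\le R\le1$, together with a sign $\pm$. We also allow $z$ and $w$ to be exchanged, here and in all the formulas. With $N'=\lceil N_nR/\rho_n\rceil$, put
$$\zeta=\Big(\frac{z-a}R\Big)^{\pm N'},\qquad\xi=\Big(\frac{w-b}{\rho_n}\Big)^{N_n},\qquad t_\gamma=\frac{\log|\zeta|}{N_n},$$
$$U_\gamma=\frac{e^{-N_n}}{(\zeta+\zeta^{-1})(1+\xi)(w-b)} .$$
Near $\gamma$, the function $t_\gamma$ is approximately $\pm(|z-a|-R)/\rho_n$. The function $U_\gamma$ has simple poles on $2N'$ vertical lines and on $N_n+1$ horizontal lines.

These lines cut the three faces of the box $\{|t_\gamma|\le1,\ |\xi|\le e^{N_n}\}$ in circles. The circle $\{t_\gamma=-1,\ w=b\}$ is called *exceptional*. The other circles are the *children* of $\gamma$. They are edges of generation $n+1$, with signs chosen so that their functions $t$ increase on leaving the box.

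Children on the same face have the same function $t$. Call these three functions $t_1,t_2,t_3$. Fix a smooth $\chi$, equal to 1 on $(-\infty,\frac1{10}]$ and to 0 on $[\frac15,\infty)$, and put
$$\psi_\gamma=\chi(t_1)\chi(t_2)\chi(t_3),\qquad S_\gamma=\operatorname{spt}d\psi_\gamma .$$

Choose disjoint balls $B_i$ in the unit ball, disjoint from $\mathcal F$, such that every neighbourhood of every point of $\mathcal F$ contains one of them. At the centre of each, place an initial horizontal edge of radius $\rho_{n_i-1}$. Its generation $n_i\ge n_0$ is so large that all its descendants stay in $\frac12B_i$, and the $n_i$ are distinct. For an initial edge, the exceptional circle is also counted as a child.

Summing over all the edges so generated, define
$$u=z+w+\sum_\gamma\psi_\gamma U_\gamma .$$

The children of an edge have total length at most $KN_n$ times its length. So the total length $L_n$ of generation $n$ is at most $e^{Kn^2}$. The polar lines of $U_\gamma$ have area at most $KN_nR\rho_n$ in $\operatorname{spt}\psi_\gamma$, and the projections of $\operatorname{spt}\psi_\gamma$ to the two axes have area at most $KR\rho_n$. These areas are summable, because
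$$\sum_nN_nL_n\rho_n<\infty. \tag{6.1}$$
By the Borel–Cantelli lemma, almost every horizontal or vertical line meets only finitely many supports. In particular $u$ is defined almost everywhere.

We record the geometry of the supports. The children of $\gamma$ are at distance at least $\rho_n/(KN_n)$ from each other, from the other faces, and from the polar lines of $U_\gamma$ which do not contain them.

If $\gamma$ has a parent $\gamma^-$, the children are also at such a distance from the exceptional circle, from $S_{\gamma^-}$, and from the poles of $\psi_{\gamma^-}U_{\gamma^-}$. Indeed, near $\gamma$ we have $\psi_{\gamma^-}=\chi(t_\gamma)$, and the only pole of $U_{\gamma^-}$ is the line of $\gamma$. The children lie in $\{t_\gamma=-1,0,1\}$, and the only child on that line has $t_\gamma=1$.

The supports belonging to a child and to all its descendants lie within $K\rho_{n+1}$ of that child, which is a much smaller distance. We deduce three facts.

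- Supports of the same generation are disjoint.
- Near $S_\gamma$, only $\gamma$, its children and its ancestors contribute to $u$.
- There, an ancestor of generation $i\le n-2$ contributes at most $e^{-N_i+o(N_i)}$ in each $C^j$ norm. The sum of these contributions is bounded in every $C^j$ and small in $C^1$.

### 6.2 Constructing the almost complex structure

**Lemma 9 (absorbing a cut-off).** *Let $\gamma$ have generation $n$. Near $S_\gamma$ there is a smooth vector field $X_\gamma=X^1\partial_z+X^2\partial_w$ such that $X_\gamma u=U_\gamma$ off the poles. For every fixed $j$, on $S_\gamma$,*
$$|\nabla^jX_\gamma|\le e^{-N_n/5+o(N_n)},\qquad|U_\gamma|\le e^{-N_n/5+o(N_n)}(1+|u|).$$

**Proof of lemma 9.** Put $d=\rho_{n+1}^2$. On $S_\gamma$, one of the factors $\zeta+\zeta^{-1}$ and $1+\xi$ has modulus $e^{N_n+o(N_n)}$.

Consider first the points at distance at least $d$ from the poles of $\gamma$, of its parent and of its children. There each derivative of $U_\gamma$ is at most $e^{-2N_n+o(N_n)}$, and each derivative of $u$ is at most $e^{o(N_n)}$. Also $|\partial_zu-1|\le\frac12$. We take $X=(U_\gamma/\partial_zu)\,\partial_z$.

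Now let $y\in S_\gamma$ be within $2d$ of one of these polar lines. Exchanging the variables if necessary, write the line as $\{w=w_0\}$. It is unique, and there are two cases.

*First case: $y$ is near a child $\gamma'$.* Then $\frac1{10}\le t_{\gamma'}(y)\le\frac15$. So the line is parallel to that of $\gamma'$, it is a pole of $U_{\gamma'}$, and $\psi_{\gamma'}=1$ near $y$. Put $F_*=(w-w_0)U_{\gamma'}$. Then
$$|F_*|\ge e^{-\frac65N_{n+1}+o(N_n)}=e^{-\frac95N_n+o(N_n)} .$$

*Second case: $y$ is near the exceptional circle, and $\gamma$ has a parent.* Then $\psi_{\gamma^-}=1$ near $y$. Put $F_*=(w-w_0)U_{\gamma^-}$. Then
$$|F_*|=e^{-2N_{n-1}+o(N_n)}=e^{-\frac43N_n+o(N_n)} .$$

In both cases, $F_*$ is holomorphic and comparable to $F_*(y)$ on a ball of radius $\rho_{n+1}/(KN_{n+1})$ about $y$. On the other hand, each derivative of $(w-w_0)U_\gamma$ near $y$ is at most $e^{-2N_n+o(N_n)}$. Put
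$$F=F_*+\psi_\gamma(w-w_0)U_\gamma.$$
Cauchy's estimates give
$$|F|\ge e^{-\frac95N_n+o(N_n)},\qquad|\nabla^jF|\le K_j(N_{n+1}/\rho_{n+1})^j|F| .$$

Near $y$ we have $u=v+F/(w-w_0)$. The function $v$ is smooth and $C^1$-close to $z+w$, and its derivatives are at most $e^{o(N_n)}$. The field $Y=v_w\partial_z-v_z\partial_w$ annihilates $v$, so
$$Yu=\frac{v_zF+(w-w_0)YF}{(w-w_0)^2}.$$
Since $dN_{n+1}/\rho_{n+1}\to0$, the numerator is comparable to $F$. We take
$$X=\frac{(w-w_0)^2U_\gamma}{v_zF+(w-w_0)YF}\,Y .$$
This field is smooth and has the required bounds. The bound on $U_\gamma$ follows from $|F/(w-w_0)|\le|u|+K$. A partition of unity at scale $d$ joins the two definitions of $X$. ∎

By Lemma 9, the series $\mu=\sum_\gamma\bar\partial\psi_\gamma\otimes X_\gamma$ converges in $C^\infty$, and it tends to zero as $n_0\to\infty$. Define $J$ by declaring $T^{0,1}$ to be spanned by
$$\partial_{\bar z}-\mu(\partial_{\bar z})\qquad\text{and}\qquad\partial_{\bar w}-\mu(\partial_{\bar w}).$$
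Differentiating along almost every coordinate line, we get almost everywhere
$$\bar\partial u=\sum_\gamma U_\gamma\,\bar\partial\psi_\gamma=\sum_\gamma(X_\gamma u)\,\bar\partial\psi_\gamma .$$
This is the $J$-holomorphic equation. Lemma 9 also gives
$$|\bar\partial u|\le K(1+|u|). \tag{6.2}$$

### 6.3 The energy and the singular set

For almost every $z$, the function $u(z,\cdot)$ is a smooth function plus finitely many simple poles, and it equals $z+w$ for large $w$. Let $\mathsf p(z)$ be the number of its finite poles. It defines a smooth map $\mathbb{CP}^1\to\mathbb{CP}^1$ of degree $1+\mathsf p(z)$. Hence
$$\int_{\mathbb C}\frac{|u_w|^2-|u_{\bar w}|^2}{(1+|u|^2)^2}\,dA(w)=\pi\big(1+\mathsf p(z)\big). \tag{6.3}$$
The function $\mathsf p$ is integrable by (6.1), and the same statements hold with $z$ and $w$ exchanged. Together with (6.2), this shows that $u$ has locally finite energy. Since $u$ is smooth on almost every coordinate line, $u\in W^{1,2}_{loc}(\mathbb C^2,\mathbb{CP}^1)$.

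Let $u_i$ be defined like $u$, using only the edges in $B_i$, and let $\mathsf p_i$ count its poles. Suppose $u^*\omega_{FS}$ were closed in $B_i$. Then $u_i^*\omega_{FS}-(z+w)^*\omega_{FS}$ would be a closed form with compact support, so its integral against $dA(z)$ would vanish.

By (6.3) this integral is a positive multiple of $\int\mathsf p_i\,dA$. That is positive, since the horizontal poles of the initial edge persist away from its children. So $\operatorname{spt}d(u^*\omega_{FS})$ meets every $B_i$, and therefore contains $\mathcal F$. The form $u^*\omega_{FS}$ is closed wherever $u$ is smooth. Theorem 2 is proved. ∎

## A. Appendix

**Lemma A.1.** *The non-conservative structures contain a residual subset of the space of smooth almost complex structures on $M$. If $M$ is compact, they contain an open dense subset.*

**Proof of lemma A.1.** In a chart, describe $J$ by the coframe $\theta=dz+\mu\,d\bar z$, with $\|\mu\|<1$. Write anti-invariant forms as $\alpha=\operatorname{Re}\sum a_{ij}\theta^i\wedge\theta^j$, with $a$ antisymmetric. The matrices $\mu$ and $a$ have $d_1=2p^2$ and $d_2=p(p-1)$ real components.

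The equation $\mathcal D\alpha=0$ is a quasilinear first order system for the pair $(\mu,a)$. It has rational coefficients and is linear in $a$. Its symbol at $\xi=dx_1$ is
$$(\dot\mu,\dot a)\longmapsto\xi^{0,1}\wedge\dot\alpha^{2,0}+\xi^{1,0}\wedge\dot\alpha^{1,1}.$$
The symbol is injective on the variations of $a$ alone.

If $a\ne0$, the contractions of $\alpha^{2,0}$ with vectors form a space of complex dimension at least 2. Choose such a contraction $\varphi$ independent of $\xi^{1,0}$. A suitable variation of $\mu$ gives $\dot\alpha^{1,1}=i\varphi\wedge\bar\varphi$, and
$$\xi^{1,0}\wedge\varphi\wedge\bar\varphi\notin\xi^{0,1}\wedge\Lambda^{2,0}.$$
So the symbol has rank at least $d_2+1$, and the system can be solved for the $x_1$-derivatives of $d_2+1$ components.

Consider the $m$-jets of $(\mu,a)$ with $a(0)\neq0$ which solve the system to order $m-1$. On each of finitely many semialgebraic pieces, such a jet is determined by the jets of the other $d_1-1$ components and by Cauchy data on $x_1=0$. These jets therefore form a semialgebraic set of dimension at most
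$$(d_1-1)\binom{m+2p}{2p}+O(m^{2p-1}).$$
For large $m$, this is less than the dimension $d_1\binom{m+2p}{2p}$ of the space of $m$-jets of $\mu$.

So for almost every $m$-jet of $\mu$, the linear equations $j^{m-1}(\mathcal D\alpha)(0)=0$ imply $a(0)=0$. The components of $a(0)$ are then linear combinations of these equations over the field of rational functions of $j^m\mu$. Clearing denominators gives a nonzero real polynomial $\mathbf\Delta$ and an operator $P$ with
$$P(\mathcal D\alpha)=\mathbf\Delta(j^m\mu)\,\alpha .$$

It remains to exclude zeros of infinite order, which we do by an argument going back to Tougeron [To]. Let $Z_n$ be the complexified variety of $(m+n)$-jets for which $\mathbf\Delta(j^m\mu)$ has vanishing $n$-jet at $0$. Its codimension is nondecreasing in $n$.

Suppose the codimension is eventually constant. Then each top-dimensional component of $Z_{n+1}$ is the full preimage of one of $Z_n$, and some component persists for all $n$. Every polynomial $\mu$ whose jet lies in that component makes $\mathbf\Delta(j^m\mu)$ flat at $0$, hence identically zero. This is impossible, since the $m$-jet of $\mu$ at a second point can be prescribed freely.

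Thus $\operatorname{codim}Z_n>2p$ for some $n$. Fix a compact subset of the chart. By Thom's transversality theorem, for an open dense set of structures the jet of $\mu$ avoids $Z_n$ at all points of this subset where $\|\mu\|\le\frac12$. Countably many charts cover all points and all values of $J$, which gives the residual set. Finally, on a compact manifold it is an open condition that every point has a chart in which the jet avoids $Z_n$. ∎
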